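# The Complexity of Repeated Games with One Informed Player

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the repeated games of Aumann and Maschler, two players repeat a zero-sum matrix game that is drawn once and revealed to only one of them. Known algorithms for the value take time exponential in the horizon, and under discounting they only approximate. We show that both limitations are inherent. For every fixed rational discount factor, it is undecidable whether the informed player gains anything from his information. Comparing the value of the $n$-stage game with a threshold is EXPTIME-complete for unary $n$ and 2-EXPTIME-complete for binary $n$. These results hold for fixed numbers of states and actions. Approximating the $n$-stage value within an inverse polynomial is PSPACE-complete. All lower bounds rest on one construction, in which the payoffs alone force the uninformed player to run a prescribed dynamical system.

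## 1 Introduction

Repeated games with incomplete information on one side [1,22] are the basic model for the strategic use of a secret. Nature draws a payoff matrix and shows it to Player 1. The players then play this matrix game repeatedly and observe each other's actions. Whenever Player 1 uses what he knows, he risks revealing it. Applications include arms control [1] and network security [12].

The limit of infinitely patient play is well understood. Its value is the concave hull $\operatorname{cav}u$ of the value $u$ of the game in which nobody is informed [1]. No comparable formula is known for a given horizon or discount factor. The $n$-stage value is the optimum of a linear program of size exponential in $n$ [11,12], and the discounted value is approximated by truncation or value iteration [10,12]. We address the following question:

> *Can the finite-horizon value be computed efficiently, and can the discounted value be computed exactly at all?*

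Both answers are negative.

*Our approach.* Lower bounds for dynamic games usually place a computation in the transition function. The present model has none: the state never changes, there are no private signals, and every stage has the same payoffs. We therefore build the transitions out of payoffs.

We use some hidden states as *accounts*. Each action of Player 2 withdraws from one account and, depending on the action of Player 1, pays into another. An optimal Player 2 never overdraws an account, because Player 1 could stop all further payments into it. A conservation law then determines his next withdrawals exactly. In this way his mixed action carries a point of $\mathbb R^d$ from one stage to the next. Further hidden states test linear constraints on these points. The repeated game thus simulates any safety game with linear constraints, and we derive all lower bounds from such games.

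**Related work.** Three lines of work are relevant.

*Repeated games.* Mayberry [14] showed that the discounted value can be a highly irregular function of the prior. With incomplete information on both sides, the limit value can be transcendental [15]. On the algorithmic side, Gilpin and Sandholm [7] approximate the limit value. Li and Shamma [12] give linear programs that are exponential in the horizon, and Kamble et al. [10] approximate the payoff vectors that Player 2 can guarantee under discounting. The strongest earlier lower bound that we know is indirect. Approximating $\operatorname{cav}u$ within an inverse polynomial is NP-hard [2], and this carries over to long horizons by the convergence rate in [16].

*Models with transitions.* Partially observable Markov decision processes are PSPACE-hard for a finite horizon [17] and undecidable under discounting [13]. One-sided partially observable stochastic games [9] contain both them and our model. PSPACE-hardness persists for almost-sure reachability when the hidden part of the state is static [23]. The reductions in [17,23] devote a hidden state or environment to each clause of a formula, and we do the same for linear constraints. However, all these lower bounds need transitions and do not apply to repeated games.

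*Computing with linear constraints.* We use the undecidability of emptiness for probabilistic automata [8,18], the simulation of Turing machines by recurrent networks [21], and Savitch's halving of computations [19]. Bounded runtime of linear constraint loops over the reals was recently shown to be EXPTIME-complete [24]. Our auxiliary Lemma 5 is of the same kind. We prove it directly in the form that we need.

**Contributions.** We give a simulation of linear safety games by repeated games (Theorem 1). With it we prove that the discounted value problem is undecidable (Theorem 2), and we determine the complexity of the finite-horizon value, both exactly (Theorem 3) and approximately (Theorem 4). To our knowledge, none of these questions was settled before.

## 2 Problem Statement

For a finite set $X$, let $\Delta(X)$ be the set of distributions on $X$. We write $e_x$ for a unit vector, and $[P]$ for $1$ if $P$ holds and $0$ otherwise. Inequalities between vectors are coordinatewise, and $a^+=\max(a,0)$. Input numbers are rational and written in binary unless stated otherwise.

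**Definition 1 (Repeated game).** A *repeated game* is a tuple $G=(K,I,J,(g^k)_{k\in K},p)$ with finite sets $K$ of states and $I,J$ of actions, payoff matrices $g^k\colon I\times J\to\mathbb Q$, and a prior $p\in\Delta(K)$.

A state $k$ is drawn from $p$ and told to Player 1 only. At each stage $t$, Player 1 chooses $i_t\in I$ and Player 2 simultaneously chooses $j_t\in J$. Both may randomize. The actions are announced, but the payoff $g_t=g^k(i_t,j_t)$ is not. Player 1 maximizes and Player 2 minimizes.

**Definition 2 (Values).** The *$n$-stage value* $v_n(p)$ is the value for the expected payoff $\frac1n\sum_{t\le n}g_t$. For $\lambda\in(0,1)$, the *discounted value* $v_\lambda(p)$ is the value for $\lambda\sum_{t\ge1}(1-\lambda)^{t-1}g_t$. The *non-revealing value* $u(p)$ is the value of the matrix game $\sum_kp^kg^k$.

These values exist [22]. Player 1 can always ignore the state, so $v_n(p)$ and $v_\lambda(p)$ are at least $u(p)$. The difference is what his information is worth.

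*Example 1.* Let $K=I=J=\{1,2\}$ and $g^k(i,j)=[i=j=k]$, with the uniform prior. Then $u(p)=1/4$. Playing $i=k$ earns $v_1(p)=1/2$ in a single stage. It also reveals the state, after which Player 2 can hold the payoff to $0$. ∎

We study three problems.

> Given a repeated game $G$ and a threshold $c$:
>
> The **Discounted Problem** asks, given $\lambda$, whether $v_\lambda(p)>c$.
>
> The **Finite-Horizon Problem** asks, given $n$, whether $v_n(p)>c$.
>
> The **Approximation Problem** asks, given $n$ in unary and $\varepsilon\in(0,1]$, to distinguish $v_n(p)\le c$ from $v_n(p)\ge c+\varepsilon$. Here the payoffs lie in $[-1,1]$.

Section 3 develops the simulation, and Section 4 applies it to each problem. Longer proofs are in the appendix.

## 3 A Reduction From Linear Safety Games

We treat both payoffs at once. Let $(N,\beta)$ be either $(n,1)$ or $(\infty,1-\lambda)$, and let $V$ be the value for the payoff $\sum_{t\le N}\beta^{t-1}g_t$. Thus $V=nv_n(p)$ or $V=v_\lambda(p)/\lambda$.

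### 3.1 Plans of the Uninformed Player

A *history* is a word over $I$ of length less than $N$. The empty history is $\epsilon$.

**Definition 3 (Plan).** A *plan* $y$ maps each history to a distribution in $\Delta(J)$. For a word $w=i_1i_2\cdots$ of length $N$, let
$$\gamma^k(y,w)=\sum_{t\le N}\beta^{t-1}g^k\big(i_t,\,y(i_1\cdots i_{t-1})\big),$$
where $g^k$ is extended linearly to $\Delta(J)$. The plan *guarantees* $z\in\mathbb R^K$ if $\gamma^k(y,w)\le z^k$ for all $k$ and $w$.

Vector guarantees go back to Blackwell [3]. The following description of the value is standard [6,12,22].

**Lemma 1.** $V=\min\{p\cdot z\mid\text{some plan guarantees }z\}$.

### 3.2 Linear Safety Games

Let $X_d=\{x\in\mathbb R^d\mid x\ge0,\ \sum_hx_h\le d\}$. This simplex contains $[0,1]^d$. Its vertices are $\omega_0=0$ and $\omega_h=d\,e_h$ for $1\le h\le d$.

**Definition 4 (Linear safety game).** A *linear safety game* $\mathcal L=(d,L,x_\iota)$ consists of a dimension $d$, a finite list $L$ of rational affine forms on $(\mathbb R^d)^3$, and a rational initial position $x_\iota\in X_d$.

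The game is played in rounds. At position $x$, *Proposer* offers two points $x^0,x^1\in X_d$. *Chooser* picks $a\in\{0,1\}$, and $x^a$ becomes the new position.

Proposer *survives $N$ rounds with tolerance $\eta$* if she has a strategy under which each of the first $N$ offers satisfies
$$\ell(x,x^0,x^1)\le\eta\qquad\text{for all }\ell\in L.$$
When no tolerance is mentioned, $\eta=0$. An equation stands for two forms. We write $\|L\|$ for the largest absolute coefficient of a variable in $L$.

### 3.3 The Simulation

**Definition 5 (The game $G_\beta(\mathcal L)$).** Let $H=\{0,\dots,d\}$. The set of *accounts* is $Q=\{*\}\cup(\{0,1\}\times H)$. The states and actions are
$$K=Q\sqcup L,\qquad I=\{0,1,\mathsf{reset},\mathsf{test}\},\qquad J=Q\times H\times H.$$
Accounts stand for points: $\operatorname{pos}(*)=x_\iota$ and $\operatorname{pos}(a,h)=\omega_h$. For $j=(q,h_0,h_1)\in J$, define
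$$\Theta(j)=(\operatorname{pos}(q),\omega_{h_0},\omega_{h_1}),\qquad
\operatorname{next}(i,j)=\begin{cases}(i,h_i)&\text{if }i\in\{0,1\},\\ *&\text{otherwise.}\end{cases}$$
The payoffs in the states $k\in Q$ and $\ell\in L$ are
$$g^k(i,j)=[q=k]-\beta\,[\operatorname{next}(i,j)=k],\qquad g^\ell(i,j)=[i=\mathsf{test}]\;\ell(\Theta(j)).$$

So the action $j$ withdraws one unit from $q$ and pays $\beta$ into $\operatorname{next}(i,j)$. Nothing in the rules tells Player 2 which account to use at which stage.

For $y\in\Delta(J)$, let $\mu(y)\in\Delta(Q)$ be the law of the first component of $j$, and let $\nu_i(y)\in\Delta(Q)$ be the law of $\operatorname{next}(i,j)$. Extend $\operatorname{pos}$ and $\Theta$ linearly to distributions. Then
$$\big(g^k(i,y)\big)_{k\in Q}=\mu(y)-\beta\nu_i(y),\qquad
\Theta(y)=\big(\operatorname{pos}\mu(y),\ \operatorname{pos}\nu_0(y),\ \operatorname{pos}\nu_1(y)\big),\tag{1}$$
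and $g^\ell(\mathsf{test},y)=\ell(\Theta(y))$. A mixed action thus encodes a position together with an offer.

**Lemma 2.** If Proposer survives $N$ rounds, then some plan guarantees $e_*$.

Player 2 withdraws exactly what was paid in at the previous stage, so the account payoffs telescope. The next lemma is the central one. It shows that every plan with a small total guarantee behaves in this way.

**Lemma 3.** Let the plan $y$ guarantee $z$, and put $\delta=\sum_{k\in K}z^k-1$. Then:

1. $z\ge0$, $\delta\ge0$, and $\mu(y(\epsilon))\le z|_Q$.
2. $\|\mu(y(hi))-\nu_i(y(h))\|_1\le2\delta/\beta^{|h|+1}$ for every history $hi$.
3. $\ell(\Theta(y(h)))\le\delta/\beta^{|h|}$ for every $\ell\in L$ and every history $h$ without $\mathsf{test}$.

*Proof.* For a history $h=i_1\cdots i_{m-1}$, write $y_t=y(i_1\cdots i_{t-1})$ and define the *balance*
$$R(h)=z|_Q+\sum_{t<m}\beta^t\nu_{i_t}(y_t)-\sum_{t\le m}\beta^{t-1}\mu(y_t)\ \in\mathbb R^Q.$$

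For every account $q$, Player 1 has an action that never pays into $q$: take $0$ if $q=*$, and $\mathsf{reset}$ otherwise. Extend $h$ to a word $w$ of length $N$ by repeating this action. From stage $m$ on there are no payments into $q$, and all withdrawals are nonnegative. By (1),
$$z^q\ \ge\ \gamma^q(y,w)\ \ge\ z^q-R(h)^q.$$
Hence $R(h)\ge0$. For $h=\epsilon$ this gives $\mu(y(\epsilon))\le z|_Q$.

All $\mu(y_t)$ and $\nu_{i_t}(y_t)$ are distributions. The coordinates of $R(h)$ therefore sum to $\delta_Q=\sum_{q\in Q}z^q-1$, whatever $h$ is. So $\|R(h)\|_1=\delta_Q\ge0$.

A word without $\mathsf{test}$ shows that $z^\ell\ge0$ for each $\ell\in L$. Since $\delta=\delta_Q+\sum_\ell z^\ell$, the numbers $\delta_Q$ and $z^\ell$ lie in $[0,\delta]$. This proves the first claim.

The second claim follows from
$$R(h)-R(hi)=\beta^{|h|+1}\big(\mu(y(hi))-\nu_i(y(h))\big).$$
For the third, extend $h$ by one $\mathsf{test}$ and then only by $\mathsf{reset}$. The payoff in state $\ell$ is $\beta^{|h|}\ell(\Theta(y(h)))$, and it is at most $z^\ell\le\delta$. ∎

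It remains to choose priors that reward a small $\delta$.

**Theorem 1.** Let $\mathcal L$ be a linear safety game.

(a) Equip $G_{1-\lambda}(\mathcal L)$ with the uniform prior $p$. Then $v_\lambda(p)\ge\lambda/|K|$, with equality iff Proposer survives forever. If some triple in $X_d^3$ satisfies all constraints, then $u(p)=\lambda/|K|$.

(b) Let $W=2|K|-1$. Equip $G_1(\mathcal L)$ with the prior $p$ that gives $1/W$ to $*$ and $2/W$ to every other state. Put $D=Wn\,v_n(p)-1$. Then $D\ge0$, and Proposer survives $n$ rounds with tolerance $(1+2d\|L\|)D$. Moreover, $D=0$ iff Proposer survives $n$ rounds.

*Example 2.* Let $d=1$ and $x_\iota=0$, with constraints $x^0=x/2$, $x^1=(1+x)/2$ and $x\le9/10$. If Chooser always picks $1$, the positions are $0,\frac12,\frac34,\frac78,\frac{15}{16}$. Proposer survives four rounds but not five. The game $G_1(\mathcal L)$ has ten states, and $v_n(p)=1/(19n)$ holds exactly for $n\le4$. ∎

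## 4 Computational Complexity

### 4.1 The Discounted Problem Is Undecidable

**Theorem 2.** Fix any rational $\lambda\in(0,1)$. It is undecidable whether $v_\lambda(p)>u(p)$, even for games with $124$ states, the uniform prior, four actions for Player 1, and a fixed number of actions for Player 2. In particular, the Discounted Problem is undecidable.

We reduce from the following problem, which is undecidable by Hirvensalo [8] in the form given by Rote [18]. Given two rational stochastic $20\times20$ matrices $M_0,M_1$, decide whether some product satisfies $e_2^\top M_{a_1}\cdots M_{a_t}e_1>1/20$.

*Proof.* Let $d=20$ and $x_\iota=e_2$, with the constraints
$$x^0=M_0^\top x,\qquad x^1=M_1^\top x,\qquad x_1\le1/20.$$
The offers of Proposer are determined by the position. She survives forever iff no product exceeds $1/20$. The triple $(0,0,0)$ satisfies all constraints. By Theorem 1(a), $v_\lambda(p)>u(p)=\lambda/|K|$ iff some product exceeds $1/20$. There are $43$ accounts and $81$ forms, so $|K|=124$. ∎

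In these instances, $e_*$ can be guaranteed iff Proposer survives forever, by Lemmas 1 and 2 and Theorem 1(a). So the sets that are approximated in [10] cannot be computed exactly.

**Corollary 1.** For every rational discount factor in $(0,1)$, it is undecidable whether a player can guarantee a given rational upper bound in a discounted repeated game with vector payoffs.

*Remark 1.* The Discounted Problem is semi-decidable, since truncation approximates $v_\lambda$ with a known error. For a finite horizon, the question in Theorem 2 is easy. Player 2 can repeat his one-stage optimal action, and Player 1 can ignore the state until the last stage. This gives $(n-1)u+v_1\le nv_n\le nv_1$. Hence $v_n(p)>u(p)$ iff $v_1(p)>u(p)$, which linear programming decides in polynomial time.

### 4.2 The Finite-Horizon Problem Is EXPTIME-complete

**Theorem 3.** The Finite-Horizon Problem is EXPTIME-complete for unary $n$ and 2-EXPTIME-complete for binary $n$. In both cases, hardness holds for fixed sets $K,I,J$ with $|I|=4$ and a fixed prior.

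For the upper bounds, Lemma 1 is a linear program of size polynomial in $G$, $n$ and $|I|^n$. The lower bounds follow from Lemmas 4–6. We express a computation by linear inequalities, and then check exponentially many of its steps in $n$ rounds.

**Computations as iterated maps.** The first step is due to Siegelmann and Sontag [21]. Appendix B recalls their construction in the form used here.

**Lemma 4.** For every deterministic Turing machine that halts on all inputs, there are a rational $m\times m$ matrix $A$ and a polynomial-time map from inputs $w$ to rational vectors $\hat s_0\ge0$ with the following property. Let $\hat s_{t+1}=(A\hat s_t)^+$.

- If the machine rejects $w$, the first coordinate of $\hat s_t$ is zero for all $t\ge1$.
- If it accepts $w$ in $T$ steps, this coordinate is positive for some $1\le t\le O(T+|w|+1)$.

Multiplying $A$ or $\hat s_0$ by a positive number does not change which coordinates vanish. We therefore assume that $\|\hat s_0\|_1\le1$ and that every column of $A$ has $1$-norm at most $1/3$.

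**Removing the nonlinearity.** The inequalities $s'\ge0$ and $s'\ge As$ only give $s'\ge(As)^+$. To force equality, we let each step also carry its share of a dual certificate.

A *record* is a triple $r=(s,\pi,c)\in\mathbb R_{\ge0}^m\times\mathbb R_{\ge0}^m\times\mathbb R_{\ge0}$. For records $r$ and $r'=(s',\pi',c')$, define two systems of linear constraints:
$$\begin{aligned}
\mathsf{Step}(r,r')&:\quad s'\ge As,\qquad s'_1=0,\qquad \pi\le\tfrac12\mathbf 1+A^\top\pi',\qquad c\ge c'+\tfrac12\mathbf 1\cdot s';\\
\mathsf{Ends}(r,r')&:\quad s=\hat s_0,\qquad c\le\pi\cdot A\hat s_0,\qquad \pi'=0.
\end{aligned}$$
A *chain of length $T$* is a sequence of records $r_0,\dots,r_T$ that satisfies $\mathsf{Ends}(r_0,r_T)$ and $\mathsf{Step}(r_t,r_{t+1})$ for all $t<T$.

**Lemma 5.** A chain of length $T$ exists iff the first coordinate of $\hat s_t$ is zero for all $1\le t\le T$. In that case, there is one with all entries in $[0,1]$.

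**Halving the chain.** Proposer names the two ends of a chain and then repeatedly names a midpoint. Chooser selects the half to be inspected.

**Lemma 6.** For $n\ge2$, one can construct in time polynomial in $|w|+\log n$ a linear safety game in which Proposer survives $n$ rounds iff a chain of length $2^{n-1}$ exists. Its dimension and its number of forms depend only on the machine.

*Proof of the lower bounds in Theorem 3.* Fix a machine for an EXPTIME-complete language. Choose $n$, polynomial in $|w|$, such that $2^{n-1}$ exceeds the bound in Lemma 4. By Lemmas 4–6, Proposer survives $n$ rounds iff the machine rejects $w$. By Theorem 1(b), $v_n(p)>1/(Wn)$ iff it accepts. The sets $K,I,J$ and the prior depend only on the machine.

For a 2-EXPTIME-complete language, the same argument uses $n=2^{\operatorname{poly}(|w|)}$, which has polynomially many bits. ∎

By the time hierarchy theorem, no algorithm computes $v_n(p)$ in time polynomial in $n$ and the size of $G$. This conclusion needs no complexity assumption.

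### 4.3 The Approximation Problem Is PSPACE-complete

The instances above may have an extremely small gap. Allowing an error lowers the complexity, but only to PSPACE.

**Theorem 4.** The Approximation Problem is PSPACE-complete. It is in PSPACE for binary $\varepsilon$, and it is PSPACE-hard even if $|I|=4$ and $1/\varepsilon$ is given in unary.

The theorem combines Lemmas 7 and 8 with Theorem 1(b).

**Lemma 7.** The Approximation Problem is in PSPACE.

For hardness, let $\Phi$ be a CNF formula with $r$ clauses over variables $b_1,\dots,b_m$, where $m\ge2$ is even. The variables are set in order, the odd ones by a maximizer and the even ones by fair coins. Let $\operatorname{val}(\Phi)$ be the maximal probability of satisfying $\Phi$. It is PSPACE-hard to distinguish $\operatorname{val}(\Phi)=1$ from $\operatorname{val}(\Phi)\le1/2$. This follows from the public-coin interactive proofs for PSPACE with perfect completeness [20]; see also [5].

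**Lemma 8.** Let $n=m+1$. From $\Phi$ one can construct in polynomial time a linear safety game with polynomially bounded coefficients such that:

1. If $\operatorname{val}(\Phi)\le1/2$, then Proposer survives $n$ rounds.
2. If $\operatorname{val}(\Phi)=1$ and Proposer survives $n$ rounds with tolerance $\eta$, then $\eta\ge1/(4n(n+r))$.

*Proof of hardness in Theorem 4.* Apply Theorem 1(b). In the first case, $v_n(p)=1/(Wn)$. In the second,
$$v_n(p)-\frac1{Wn}\ \ge\ \frac1{4n^2(n+r)\,W\,(1+2d\|L\|)},$$
which is an inverse polynomial. The payoffs are polynomially bounded, so scaling them into $[-1,1]$ preserves an inverse polynomial gap. ∎

*Remark 2.* Hardness needs a vanishing error. For payoffs in $[-1,1]$, we have $0\le v_n-\operatorname{cav}u\le\sqrt{2\ln|K|/n}$ [16]. So an error $\varepsilon$ is achieved by solving the linear program for the horizon $\min(n,\lceil2\ln|K|/\varepsilon^2\rceil)$, where $|K|\ge2$. For fixed $\varepsilon$ and $|I|$, this takes polynomial time. Theorem 4 shows that the running time cannot also be polynomial in $1/\varepsilon$, unless P = PSPACE.

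## 5 Conclusion

A secret that never changes, together with observed actions, suffices to simulate controlled linear dynamics. This settles the complexity of the discounted and finite-horizon values in the model of Aumann and Maschler. The lower bounds extend to every model that contains it, such as games with incomplete information on both sides. Our hard instances have a bounded but large number of states. We do not know whether the Discounted Problem is decidable for two states.

## A Proofs for Section 3

### A.1 Proof of Lemma 1

Let $\tau$ be a strategy of Player 2. For a history $h$ of length $t-1$, let $y(h)$ be the law of $j_t$ when Player 1 plays $h$ regardless of what he observes. Against a fixed word $w$, the strategy $\tau$ yields $\gamma^k(y,w)$ in state $k$. Player 1 may choose the word depending on $k$. His best-response value against $\tau$ is therefore at least
$$F(y)=\sum_kp^k\sup_w\gamma^k(y,w).$$

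Conversely, let Player 2 follow a plan $y$. Given the state and the past, $i_t$ and $j_t$ are independent. So the expected payoff in state $k$ is an average of the numbers $\gamma^k(y,w)$, and Player 1 obtains at most $F(y)$.

Hence $V=\inf_yF(y)$. The set of plans is compact in the product topology. The function $F$ is continuous, because $N$ is finite or $\beta<1$. So the infimum is attained. ∎

### A.2 Proof of Lemma 2

Fix a surviving strategy of Proposer. For a history $h$, let $\bar h\in\{0,1\}^*$ be its suffix after the last $\mathsf{reset}$ or $\mathsf{test}$, or all of $h$ if there is none. Let $(x^0,x^1)$ be her offer after the choices $\bar h$. Let $\alpha_0,\alpha_1\in\Delta(H)$ be the barycentric coordinates of $x^0,x^1$ in $X_d$. Define recursively
$$y(h)=\mu_h\otimes\alpha_0\otimes\alpha_1,\qquad\mu_\epsilon=e_*,\qquad\mu_{hi}=\nu_i(y(h)).$$

By induction, $\operatorname{pos}\mu_h$ is the position after the choices $\bar h$. Since $|\bar h|<N$, the triple $\Theta(y(h))$ satisfies all constraints. So every stage payoff in a state $\ell\in L$ is at most $0$.

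Along a word $w$, let $\mu_t$ denote $\mu_h$ for the prefix $h$ of length $t-1$. By (1), the account payoffs of the first $m$ stages sum to
$$\sum_{t\le m}\beta^{t-1}(\mu_t-\beta\mu_{t+1})=e_*-\beta^m\mu_{m+1}\le e_*.$$
Take $m=N$, or let $m\to\infty$. ∎

### A.3 Proof of Theorem 1

**(a)** By Lemmas 1 and 3, $V$ is the minimum of $(1+\delta)/|K|$ over all guaranteed vectors, and $\delta\ge0$. Thus $v_\lambda(p)\ge\lambda/|K|$. If Proposer survives forever, Lemma 2 gives equality.

Conversely, suppose that equality holds. Then some plan $y$ guarantees a vector with $\delta=0$. For $h\in\{0,1\}^*$, put $y_h=y(\mathsf{reset}\,h)$. After the choices $h$, let Proposer offer $(\operatorname{pos}\nu_0(y_h),\operatorname{pos}\nu_1(y_h))$.

By Lemma 3(2), $\mu(y_\epsilon)=e_*$ and $\mu(y_{ha})=\nu_a(y_h)$. So the position after $h$ is $\operatorname{pos}\mu(y_h)$, and position and offer together form $\Theta(y_h)$. By Lemma 3(3), this triple satisfies all constraints.

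Finally, the average payoff matrix is
$$\frac1{|K|}\Big(\lambda+[i=\mathsf{test}]\sum_{\ell\in L}\ell(\Theta(j))\Big).$$
Player 1 secures $\lambda/|K|$ with action $0$. Every triple in $X_d^3$ equals $\Theta(y)$ for some $y\in\Delta(J)$. A triple that satisfies all constraints therefore holds Player 1 to $\lambda/|K|$.

**(b)** Let $y$ guarantee a vector $z$ that attains the minimum in Lemma 1. Then
$$D=W\,p\cdot z-1=\delta+\sum_{k\ne*}z^k.$$
By Lemma 3(1), both terms are nonnegative, so both lie in $[0,D]$. The same claim shows that $\mu(y(\epsilon))$ has mass at most $D$ outside $*$. Hence $\|\mu(y(\epsilon))-e_*\|_1\le2D$.

After the choices $h\in\{0,1\}^{<n}$, let Proposer offer $(x^0,x^1)=(\operatorname{pos}\nu_0(y(h)),\operatorname{pos}\nu_1(y(h)))$. The current position $x$ is $\operatorname{pos}e_*$ if $h=\epsilon$, and $\operatorname{pos}\nu_a(y(h'))$ if $h=h'a$.

Every account satisfies $\|\operatorname{pos}(q)\|_1\le d$. By the bound above and Lemma 3(2) with $\beta=1$,
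$$\|x-\operatorname{pos}\mu(y(h))\|_1\le2dD.$$
With Lemma 3(3), this gives
$$\ell(x,x^0,x^1)\le\ell(\Theta(y(h)))+2d\|L\|D\le(1+2d\|L\|)D.$$

In particular, $D=0$ implies that Proposer survives $n$ rounds. The converse follows from Lemma 2, since $p\cdot e_*=1/W$. ∎

## B Proofs for Section 4.2

### B.1 Proof of Lemma 4

We follow [21]. At a constant-factor cost in time, replace the machine by one with two binary stacks and with halting states that loop. Encode the control state by a unit vector. Encode a stack $f_1\cdots f_r$, top first, by $s=\sum_i(2f_i+1)4^{-i}\in[0,1)$.

Let $\sigma(a)=a^+-(a-1)^+$. Then $\sigma(4s)$ indicates whether the stack is nonempty, and $\sigma(4s-2)$ is its top symbol, or $0$ if it is empty. Pushing $f$ gives $(s+2f+1)/4$. Popping gives $4s-2\sigma(4s-2)-1$. Both expressions are at most $1$ for every encoded stack.

The conjunction of $r$ bits is $(\text{their sum}-r+1)^+$. So we can compute, for each transition rule, the bit $f$ that indicates whether it applies. If $s'\le1$ is the stack value that the rule would produce, then $(s'+f-1)^+$ equals $s'$ when the rule applies and $0$ otherwise. Summing over the rules gives the next configuration.

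One machine step is thus a fixed composition of maps $s\mapsto(Bs)^+$, where constants are supplied by a coordinate equal to $1$ in each layer. Give each layer its own block of coordinates, and let $A$ map each block to the next, cyclically. Initially, only the block that holds the configuration is nonzero. The maps are homogeneous, so exactly one block is nonzero at any time. Take the indicator of the accepting state in the configuration block as the first coordinate. ∎

### B.2 Proof of Lemma 5

Consider a chain with records $r_t=(s_t,\pi_t,c_t)$, where subscripts denote time. Put $\theta_t=\frac12\mathbf 1+A^\top\pi_{t+1}$ for $t<T$.

If $0\le\pi_{t+1}\le\mathbf 1$, the column bound on $A$ gives $\frac16\mathbf 1\le\theta_t\le\frac56\mathbf 1$, and so $\pi_t\le\mathbf 1$. Since $\pi_T=0$, these bounds hold for all $t<T$.

Let $E_t=c_t-\pi_t\cdot As_t$. By $\mathsf{Ends}$, we have $E_0\le0\le E_T$. By $\mathsf{Step}$,
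$$E_t-E_{t+1}\ \ge\ \theta_t\cdot s_{t+1}-\pi_t\cdot As_t\ =\ (\theta_t-\pi_t)\cdot s_{t+1}+\pi_t\cdot(s_{t+1}-As_t).\tag{2}$$
All four vectors on the right are nonnegative. Summing over $t$ shows that both inner products vanish for every $t$.

Since $\theta_t>0$, in each coordinate at least one of $\theta_t-\pi_t$ and $\pi_t$ is positive. So each coordinate of $s_{t+1}$ equals $0$ or the corresponding coordinate of $As_t$. Together with $s_{t+1}\ge(As_t)^+$, this gives $s_{t+1}=(As_t)^+$. Hence $s_t=\hat s_t$ for all $t$, and $\mathsf{Step}$ makes the first coordinate zero for $1\le t\le T$.

Conversely, suppose that these coordinates are zero. Put $s_t=\hat s_t$ and $c_t=\frac12\sum_{t<t'\le T}\|s_{t'}\|_1$. Put $\pi_T=0$. Going backwards, let $\pi_t$ agree with $\theta_t$ in the coordinates where $As_t$ is positive, and let it be zero elsewhere.

As above, $0\le\pi_t\le\theta_t\le\mathbf 1$, so $\mathsf{Step}$ holds. Now (2) holds with equality, and its right side is zero. Thus $E_0=E_T=0$, which gives $\mathsf{Ends}$. Finally, $\|s_t\|_1\le3^{-t}$, so all entries lie in $[0,1]$. ∎

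### B.3 Proof of Lemma 6

A position is a tuple $(\varphi,\kappa,l,r)$ of a flag, a clock and two records. So $d=4m+4$. The initial position is $(1,1,0,0)$. For both $a\in\{0,1\}$, we impose:

1. $\varphi^a=0$ and $\kappa^a=\kappa-1/n$.
2. $\mathsf{Ends}(l^a,r^a)$, guarded by $1-\varphi$.
3. $l^0=l$, $r^0=l^1$ and $r^1=r$, guarded by $\varphi$.
4. $\mathsf{Step}(l^a,r^a)$, guarded by $n\kappa-1$.

Guarding by an expression $Z$ replaces each inequality $\ell\le0$ by $\ell\le MZ$. Here $M>0$ is a constant that bounds all these forms $\ell$ on $X_d^3$. A guarded inequality is in force when $Z=0$ and vacuous when $Z\ge1$.

By (1) in this list, round $t$ has $\varphi=[t=1]$ and $n\kappa-1=n-t$. So the second constraint is in force exactly in round $1$, the third in rounds $2,\dots,n$, and the fourth in round $n$.

Suppose that a chain of length $2^{n-1}$ exists, and take one with entries in $[0,1]$. In round $1$, Proposer offers its two ends twice. In each later round, she offers the ends of the two halves of the current segment. The segments offered in round $t$ have length $2^{n-t}$, so those in round $n$ are single steps. She survives.

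Conversely, fix a surviving strategy. We claim that the records of every position offered in round $t$ are joined by $2^{n-t}$ consecutive $\mathsf{Step}$s. For $t=n$ this is the fourth constraint. For smaller $t$, the third constraint in round $t+1$ lets us concatenate the two sequences for the next offer. For $t=1$, the claim and the second constraint give a chain of length $2^{n-1}$. ∎

## C Proofs for Section 4.3

### C.1 Proof of Lemma 7

Let $B$ be the least integer greater than $2|J|/\varepsilon$. An alternating machine first guesses $z\in[-n,2n]^K$ with denominator $B$. For $t=1,\dots,n$, it then guesses $y_t\in\Delta(J)$ with denominator $B$ and branches universally over $i_t\in I$. It accepts iff
$$p\cdot z<n(c+\varepsilon)\qquad\text{and}\qquad\sum_tg^k(i_t,y_t)\le z^k\ \text{ for all }k.$$

If it accepts, its guesses form a plan that guarantees $z$. By Lemma 1, $v_n(p)<c+\varepsilon$.

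If $v_n(p)\le c$, take an optimal plan and its least guarantee, which lies in $[-n,n]^K$. Round each mixed action to denominator $B$, moving it by at most $|J|/B$ in $1$-norm. Round the resulting guarantee upwards. Each coordinate of the guarantee grows by at most $(n|J|+1)/B<n\varepsilon$, so the machine accepts.

The machine runs in polynomial time, and alternating polynomial time equals PSPACE [4]. ∎

### C.2 Proof of Lemma 8

A position consists of a claimed value $\theta$, a parity flag $\varphi$, a clock $\kappa$, a register $b=(b_1,\dots,b_m)$, and clause markers $c_1,\dots,c_r$. Initially $\theta=1/2$ and $\kappa=1$, and all other coordinates are $0$. A literal has the value $b_i$ or $1-b_i$. For both $a\in\{0,1\}$, we impose:

1. $\varphi^a=1-\varphi$, $\ \kappa^a=\kappa-1/n$, and $b^a=(b_2,\dots,b_m,a)$.
2. $\theta^0+\theta^1\le2\theta$ and $\theta^a\le\theta+\varphi$.
3. $c_j\le1-\operatorname{lit}(b)$ for every literal $\operatorname{lit}$ of clause $j$.
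4. $\theta+\sum_jc_j\ge2-n\kappa$.

Without errors, $\varphi=0$ in odd rounds and $\varphi=1$ in even rounds. Round $t$ has $n\kappa=n-t+1$. In round $n$, the register holds the first $m$ choices, in order.

**Claim 1.** Let $\operatorname{val}(\Phi)\le1/2$. In rounds $t\le m$, Proposer sets $\theta^a$ to the value of $\Phi$ given the previous choices and $b_t=a$. In round $n$, she sets $\theta^a=0$. She sets $c_j^a=1$ if $b^a$ falsifies clause $j$, and $c_j^a=0$ otherwise.

The second and third constraints hold by these definitions. The fourth is vacuous before round $n$. In round $n$, either $b$ satisfies $\Phi$ and $\theta=1$, or some $c_j$ equals $1$. So she survives.

**Claim 2.** Let $\operatorname{val}(\Phi)=1$, and let Proposer survive with tolerance $\eta$. In odd rounds, Chooser follows a strategy that satisfies $\Phi$ for all coin outcomes. In even rounds, he picks the offer with the smaller $\theta^a$. His first $m$ choices then satisfy $\Phi$.

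By the first constraint, $\varphi$, $\kappa$ and each $b_i$ stay within $n\eta$ of their error-free values. By the second, $\theta$ grows by at most $(n+1)\eta$ per round. So in round $n$,
$$\theta\le\tfrac12+(n^2-1)\eta\qquad\text{and}\qquad n\kappa\le1+n^2\eta.$$

Every clause has a literal of value at least $1-n\eta$. The third constraint gives $c_j\le(n+1)\eta$ for all $j$. The fourth now yields
$$\tfrac12+(n^2-1)\eta+r(n+1)\eta\ \ge\ 1-n^2\eta-\eta.$$
Hence $\frac12\le\big(2n^2+r(n+1)\big)\eta\le2n(n+r)\eta$, as claimed. ∎
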